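# Edit Distance Oracles with Logarithmic and Constant Query Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An alignment oracle for strings $S$ and $T$, of lengths $m$ and $n$, returns the cost of optimally aligning any substring of $S$ with any substring of $T$. Let $N=mn$. Charalampopoulos, Gawrychowski, Mozes, and Weimann [ICALP 2021] built such an oracle in $N^{1+o(1)}$ time and space, with query time $\log^{2+o(1)}N$.

For edit distance, LCS, and all bounded integer costs, we remove the subpolynomial overhead: $O(N\log N)$ construction time and space suffice for $O(\log N)$ query time. For strings of comparable lengths, the space can be reduced to $o(N)$ while the query time stays polylogarithmic.

For arbitrary real costs we obtain constant query time with $O(N^{1+\epsilon})$ construction time and space. This bound holds for exact distances in all weighted undirected planar graphs, for which constant query time was not known with truly subquadratic space.

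## 1 Introduction

The edit distance and the longest common subsequence (LCS) of strings $S$ and $T$, of lengths $m\le n$, are computed by a dynamic program with about $N=mn$ entries. This program finds a shortest path between opposite corners of a weighted grid, the *alignment graph*. Shortest paths between other vertices of the grid are optimal alignments of substrings. We study how much more than $O(N)$ time is needed to make all their costs quickly accessible.

**Alignment oracles.** A data structure for this task is called an *alignment oracle*. Tiskin [23] treated the semi-local queries, such as all of $S$ against a substring of $T$. For general LCS queries, Sakai achieved $O(N)$ construction time with query time $O(m+n)$ [18], and later $O(\sqrt\ell\log^{1+\epsilon}\ell)$ for substrings of total length $\ell$ [19]. Charalampopoulos, Gawrychowski, Mozes, and Weimann [4] gave two oracles with construction time $N^{1+o(1)}$:

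- one with $N^{1+o(1)}$ space and $\log^{2+o(1)}N$ query time;
- one with $N\log^{2+o(1)}N$ space and $N^{o(1)}$ query time.

Mozes and Prigan [17] recently extended these bounds to all planar digraphs. To our knowledge, no oracle has combined $N\log^{O(1)}N$ space with polylogarithmic query time, even for LCS. Our first result does so.

**Theorem 1.** *Suppose that the edit costs are integers bounded by a constant, as for Levenshtein distance and LCS. For every $2\le b\le N$ there is an alignment oracle with construction time and space $O(bN\log_bN)$ and query time $O(\log_bN)$. In particular, we can achieve:*

- *$O(N\log N)$ construction time and space, and $O(\log N)$ query time;*
- *$O(N\log^{1+\epsilon}N)$ construction time and space, and $O(\log N/\log\log N)$ query time.*

For these costs, either choice improves both oracles of [4] in all three parameters. Our second result improves the first oracle of [4] for arbitrary costs.

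**Theorem 2.** *For every integer $s\ge1$, every undirected or acyclic planar graph with $M$ vertices and non-negative real edge lengths has an exact distance oracle with construction time and space $2^{O(s^2)}M^{1+O(1/s)}$ and query time $2^{O(s^2)}$. Hence, for arbitrary non-negative edit costs, we can achieve:*

- *$O(N^{1+\epsilon})$ construction time and space, and $O(1)$ query time, for any fixed $\epsilon>0$;*
- *$N^{1+o(1)}$ construction time and space, and $O(q(N))$ query time, for any $q(N)\to\infty$.*

All our constructions are deterministic.

**Planar distance oracles and patterns.** The oracles of [3, 4, 14] trace a shortest path through nested regions by point location in Voronoi diagrams. The number of candidate vertices doubles at each level, which causes the subpolynomial overhead.

For Theorem 1 we do not trace a path. Seen from a $k\times k$ piece of the grid, an outside target is described by a vector of $\pm1$ distance differences, its *pattern* [13]. Only $O(k^2)$ patterns occur, which is the area of the piece. So we can afford to tabulate the pattern that each of them induces on each subpiece.

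Zooming in through patterns is an idea of Fredslund-Hansen, Mozes, and Wulff-Nilsen [8]. Quadratic bounds on the number of patterns appear in [7, 12]. Together they give constant query time with $O(M^{3/2+\epsilon})$ space in unweighted undirected planar graphs [7]. We exploit the short boundaries of grid pieces, and show that a recursive use of Tiskin's seaweed combing [23] produces each table entry in constant time.

With real lengths the number of patterns is unbounded, and no truly subquadratic oracle with constant query time was known (see [11]). For Theorem 2 we search along a shortest-path separator [22], keeping a constant number of candidates per step as in [4, 14]. We replace point location by table lookups. The tables are small because, of two targets that rank six parts of the separator in the same order, one certifies that some part is useless for the other. This argument is inspired by the inference dimension of Kane, Lovett, Moran, and Zhang [9].

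**Conditional lower bounds.** Under the Strong Set Disjointness Conjecture, an oracle for strings of length $n$ with query time $Q$ needs space $n^2/(Q^2\log^{O(1)}n)$ [1, 4]. Theorem 1 meets this bound up to polylogarithmic factors. The bound leaves room for less space at slower query times, and we prove the following tradeoff.

**Theorem 3.** *For the costs of Theorem 1 and every $1\le t\le m$, an alignment oracle with space $O(N\log N/t)$ and query time $O((t^2+\log N)\log N)$ can be constructed in $O(N\log N)$ time.*

If $m\ge\log N$, linear space therefore suffices for query time $O(\log^3N)$. The small-space tradeoff in [4] has query time $\tilde O(\sqrt N+t^2)$ at space $\tilde O(N/t+n)$. Theorem 3 removes the $\sqrt N$ term.

**What remains open.** For unbounded costs, we do not achieve $N\log^{O(1)}N$ space and polylogarithmic query time together, and we do not improve the second oracle of [4]. For bounded costs, we leave open whether $O(N)$ construction time suffices for polylogarithmic query time.

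## 2 Preliminaries

The alignment graph has vertices $(x,y)$ for $0\le x\le m$ and $0\le y\le n$, with the row $x$ increasing downwards. The edges entering $(x,y)$ from above, from the left, and diagonally carry the costs of deleting $S[x]$, inserting $T[y]$, and substituting $T[y]$ for $S[x]$. Unit squares are called *cells*. Write $u\preceq v$ if $u$ is at most $v$ in both coordinates. A query asks for $\operatorname{dist}(u,v)$, where $u\preceq v$.

We use the word RAM. Costs can be evaluated, added, subtracted, and compared in constant time.

**LCS graphs.** In an *LCS graph*, horizontal and vertical edges have length 1. Each cell is either a *match*, with a diagonal edge of length 0, or a *mismatch*, with no diagonal edge. The matches may be placed arbitrarily. A *chain* is a sequence of cells that strictly increases in both coordinates. Thus $\operatorname{dist}(u,v)$ is $\|v-u\|_1$ minus twice the length of a longest chain of matches between $u$ and $v$.

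The next lemma is a form of Tiskin's blow-up [23]. It lets us prove Theorems 1 and 3 for LCS graphs only.

**Lemma 4.** *If all costs are integers in $[0,w]$, then each query reduces in constant time to a query in an LCS graph with $2wm\times2wn$ cells.*

*Proof.* Give each cell the score $\sigma=\max\{0,\text{deletion}+\text{insertion}-\text{substitution}\}\le2w$. The answer to a query is the cost of deleting one substring and inserting the other, minus the maximum score of a chain. The first term comes from prefix sums.

Replace each cell by a $2w\times2w$ square whose matches are the first $\sigma$ cells of its diagonal. A chain of total score $a$ gives a chain of $a$ matches.

Conversely, cut a chain of matches wherever two consecutive matches lie in squares that differ in both coordinates. Within each part, the offsets of the matches in their squares strictly increase. So the part has at most as many matches as the score of its last square, and these last squares form a chain. ∎

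**Staircases.** The *diagonal* of $(x,y)$ is $\delta(x,y)=y-x$. The diagonal of a cell is that of its top-left and bottom-right corners. For a rectangle $P$ of the grid, let $K_P$ be the interval of diagonals of its vertices.

A *staircase* of $P$ goes from its bottom-left to its top-right corner by steps up and right. It meets each diagonal of $K_P$ once, so a function on a staircase is a function on $K_P$. The *exit* of $P$ is the staircase along its bottom and right sides.

In an LCS graph, put $d(u,v)=\operatorname{dist}(u,v)$ if $u\preceq v$. If $u$ is weakly below and left of $v$, or weakly above and right of it, put $d(u,v)=|\delta(u)-\delta(v)|$. These definitions agree where they overlap. They leave $d(u,v)$ undefined only when $u$ is strictly below and strictly right of $v$.

Consider a cell with top-left corner $a$, bottom-right corner $c$, and other corners $l,r$. Whenever $d(c,v)$ is defined,

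$$d(a,v)=\begin{cases}d(c,v)&\text{for a match,}\\ 1+\min\{d(l,v),d(r,v)\}&\text{for a mismatch.}\end{cases}\tag{1}$$

For $c\preceq v$ this is the usual LCS recurrence. Otherwise all four corners lie on the same side of $v$, and both expressions equal $|\delta(a)-\delta(v)|$.

**Recursive decomposition.** Fix a power of two $\beta\ge2$. The *pieces of height $h$* are the aligned squares with $\beta^h\times\beta^h$ cells, clipped to the grid and including their boundary vertices. They form a tree of depth $O(\log_\beta n)$ whose root is the whole grid, with at most $\beta^2$ children per piece. We give each single cell four more children, its corners, viewed as degenerate pieces.

**Multiple-source shortest paths.** We use the following theorem of Klein [10]; see also [2]. Let $a_0,\dots,a_k$ be a simple path along a face of a connected undirected plane graph with $M$ vertices and non-negative lengths. In $O(M\log M)$ time one can compute shortest-path trees $T_0,\dots,T_k$ rooted at these vertices, given by $T_0$ and the changes of parent pointers from each tree to the next. There are $O(M)$ changes in total. Afterwards, any $\operatorname{dist}(a_z,v)$ is available in $O(\log M)$ time.

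## 3 The Alignment Oracle

This section proves Theorem 1. We first develop a compact description of all the functions $d(\cdot,v)$ on a staircase.

**Words and chambers.** Let $K=[p,q]$ be an interval of integers, and call $p+1,\dots,q$ its *wires*. For $p<i<q$, the operator $\tau_i$ acts on a function $D:K\to\mathbb Z$ by replacing $D(i)$ with $1+\min\{D(i-1),D(i+1)\}$. It commutes with pointwise minima and with adding constants.

A *word* over $K$ is a sequence $W=i_1\cdots i_L$ of such indices. With $C_j(z)=|z-j|$, define

$$W[\ell,j]=\tau_{i_1}\cdots\tau_{i_\ell}C_j\qquad(0\le\ell\le L,\ j\in K).$$

We have $\tau_iC_j=C_j$ for $j\ne i$, and $\tau_iC_i=1+\min\{C_{i-1},C_{i+1}\}$. Therefore

$$W[\ell,j]=\begin{cases}1+\min\{W[\ell-1,j-1],\,W[\ell-1,j+1]\}&\text{if }j=i_\ell,\\ W[\ell-1,j]&\text{otherwise.}\end{cases}\tag{2}$$

We call $(\ell,j)$ a *chamber* with *time* $\ell$, and identify it with $(\ell-1,j)$ when $j\ne i_\ell$. Thus $W$ has $L+|K|$ chambers.

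To *comb* $W$, start with the identity permutation $\pi_0$ of the wires. At the letter $i=i_\ell$, swap the entries in positions $i$ and $i+1$ if they are in increasing order, obtaining $\pi_\ell$. Each pair of wires is swapped at most once.

Let $X_{\ell,j}=\{\pi_\ell(i):i\le j\}$. For a set $X$ of wires, put $D_X(z)=|X\,\triangle\,\{p+1,\dots,z\}|$. The function $D_X$ starts at $|X|$, steps down by one at each wire in $X$, and steps up by one at every other wire. The following is the standard property of combing [23], in the form we need.

**Lemma 5.** $W[\ell,j]=D_{X_{\ell,j}}$.

*Proof.* This holds for $\ell=0$. By (2), the induction step only concerns $j=i_\ell$. Let $Y=X_{\ell-1,j-1}$, $a=\pi_{\ell-1}(j)$, and $a'=\pi_{\ell-1}(j+1)$. Adding a wire $a$ to a set adds to its function the function $e_a$, which is $-1$ on $z\ge a$ and $+1$ elsewhere. Hence

$$W[\ell,j]=1+\min\{D_Y,\ D_Y+e_a+e_{a'}\}=D_Y+e_{\max\{a,a'\}}.$$

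Finally, $\pi_\ell(j)=\max\{a,a'\}$. ∎

Restricting to a subinterval lets us replace a long word by a short one.

**Lemma 6.** *Let $K'=[p',q']\subseteq K$. In $O(L+|K|)$ time we can compute a word $W'$ over $K'$ and, for each chamber $\alpha$ of $W$, a chamber $\alpha'$ of $W'$ and an integer $c$ such that*

$$W[\alpha]\big|_{K'}=W'[\alpha']+c.$$

*The word $W'$ has one letter for each pair of wires of $K'$ that is swapped when combing $W$.*

*Proof.* Comb $W$, and let $\pi'$ be the subsequence of the current permutation formed by the wires of $K'$, indexed from $p'+1$. It changes only when two of these wires are swapped. They then occupy adjacent positions $i',i'+1$ of $\pi'$, in increasing order, and we append $i'$ to $W'$. Combing $W'$ thus reproduces the evolution of $\pi'$.

For a chamber $(\ell,j)$, put $X=X_{\ell,j}$ and $X'=X\cap(p',q']$. Let $\ell'$ be the number of letters appended up to time $\ell$, and let $j'=p'+|X'|$. Then $X'$ is the set of the chamber $(\ell',j')$ of $W'$. By Lemma 5, the two chambers have functions with the same steps on $K'$. These functions differ by $c=D_X(p')-|X'|$.

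For every $j$ we maintain $|X'|$, $D_X(p')$, and the current chambers of both words. A letter $i$ changes only the set $X_{\ell,i}=X_{\ell,i-1}\cup\{\pi_\ell(i)\}$, so it takes constant time. ∎

**The oracle.** A vertex $v$ is *beyond* a piece $P$ if $v\notin P$ and $v$ is weakly below and right of the top-left corner of $P$. We give each piece a word $W_P$ over $K_P$. A pair $(\alpha,c)$ *represents* $v$ in $P$ if $d(\cdot,v)=W_P[\alpha]+c$ on the exit of $P$.

The root has the empty word. Let $P'$ be a child of $P$, with bottom-right corner $(x',y')$. Let $\Gamma$ be the staircase of $P$ that goes up to row $x'$, right to column $y'$, up to the top of $P$, and then right. It contains the exit of $P'$.

Move $\Gamma$ to the exit of $P$ by passing over one cell at a time, for instance in row-major order. Let $E$ be the word of the diagonals of the mismatches passed. We obtain $W_{P'}$ by applying Lemma 6 to the concatenation $EW_P$ and the interval $K_{P'}$.

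**Lemma 7.** *In $O(|P|+|W_P|)$ time, where $|P|$ is the number of vertices of $P$, we can compute $W_{P'}$ and two tables:*

1. *For each $v\in P$ beyond $P'$, a pair that represents $v$ in $P'$.*
2. *For each chamber $\alpha$ of $W_P$, a pair $(\alpha',c')$ such that, whenever $(\alpha,c)$ represents a vertex beyond $P$, the pair $(\alpha',c+c')$ represents it in $P'$.*

*Proof.* By (1), moving a staircase backwards over a match leaves $d(\cdot,v)$ unchanged as a function on $K_P$. Moving it backwards over a mismatch on diagonal $i$ applies $\tau_i$.

A vertex $v\in P$ beyond $P'$ lies on one of the intermediate staircases, say after $\ell$ mismatches have been passed. On that staircase, $d(\cdot,v)=C_{\delta(v)}$. So on $\Gamma$ this function is $(EW_P)[\ell,\delta(v)]$.

If $((\ell,j),c)$ represents a vertex $v$ beyond $P$, then on $\Gamma$ the function $d(\cdot,v)$ is $(EW_P)[|E|+\ell,j]+c$. In both cases Lemma 6 gives the required entry. ∎

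The oracle consists of these tables for all pieces and their children.

**Lemma 8.** *A piece $P$ of height $h$ has $|W_P|=O(\min\{\beta^h,m\}^2)$. The oracle takes $O(\beta^2N\log_\beta n)$ space and construction time.*

*Proof.* The piece has at most $2\beta^h$ wires, so Lemma 6 gives $|W_P|=O(\beta^{2h})$.

Suppose $\beta^h\ge m$, so that $P$ spans all rows, and let $y_1$ be its last column. We claim that all letters of $W_P$ exceed $y_1-m$. In the word from which $W_P$ is derived, the letters of $E$ come from cells to the right of $P$, and so exceed $y_1-m$. The remaining letters do too, by induction from the root. Thus the wires up to $y_1-m$ never move. This proves the claim, and shows that only the last $m$ wires of $K_P$ can be swapped. Hence $|W_P|\le\binom m2$.

There are $O(N/\beta^{2h})$ pieces of height $h$ when $\beta^h\le m$, and $O(n/m)$ otherwise. So $\sum(|P|+|W_P|)=O(N)$ at every height. Each piece has at most $\beta^2$ children, and Lemma 7 gives the bound. ∎

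**Query.** Given $u\preceq v$, return 0 if $u=v$. Otherwise descend from the root to the leaf $\{u\}$ through pieces that contain $u$. Each next piece is found in constant time from the coordinates of $u$.

The first piece that does not contain $v$ has $v$ beyond it, and the first table gives a pair representing $v$ there. At each later step, the second table updates the pair. At the leaf, the exit is the single vertex $u$ and the only chamber has the function $0$. The final integer $c$ is therefore $\operatorname{dist}(u,v)$.

The query takes $O(\log_\beta n)$ time. Choosing $\beta=\Theta(\sqrt b)$ proves Theorem 1. ∎

## 4 Constant Query Time for Arbitrary Costs

We prove Theorem 2 by reducing it to the following problem on two faces.

**Proposition 9.** *Let $H$ be a connected undirected plane graph with $M$ vertices and non-negative lengths. Let $a_0,\dots,a_k$ and $a'_0,\dots,a'_k$ be simple paths, each along a face. Put $f_u(z)=\operatorname{dist}(u,a_z)$ and $g_v(z)=\operatorname{dist}(a'_z,v)$. After $2^{O(s^2)}M^{1+O(1/s)}$ preprocessing time, $\min_z\,(f_u(z)+g_v(z))$ can be computed for any $u,v$ in $2^{O(s^2)}$ time.*

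The case $k=0$ is trivial, so assume $k\ge1$. Set $A=\lceil M^{1/s}\rceil$ and $B=\lceil M^{1/s^2}\rceil$.

**Intervals.** Recursively split $[0,k]$ into at most $B$ intervals of nearly equal length, with consecutive intervals sharing an endpoint. Stop at length 1. This gives a tree of depth at most $s^2$. For an interval $I$, write

$$\mu_I(u,v)=\min_{z\in I}\,(f_u(z)+g_v(z)).$$

We contract the graph for each interval, as in Das et al. [5]. Take the shortest-path trees $T_z$ rooted at the vertices $a'_z$. Let $V_I$ consist of the vertices whose parent is not the same in all $T_z$ with $z\in I$. It includes the roots of these trees. Since there are $O(M)$ parent changes, $\sum_I|V_I|=O(M)$ at each depth.

From any vertex $v$, following the unchanged parent pointers leads to a first vertex $r_I(v)\in V_I$. The difference $g_v-g_{r_I(v)}$ is constant on $I$.

For each $v\in V_I$ and each child $J$ of $I$, we store $r_J(v)$ and this constant for $J$. We also store the corresponding data for every vertex at the root interval, and the two function values at each leaf. To compute the pointers, replay the parent changes in a dynamic tree [21], once per depth. Upon reaching $J$, mark $V_J$, find the nearest marked ancestors of the vertices in $V_I$, and remove the marks. This takes $O(BM\log M)$ time per depth.

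Define sets $U_I$ and pointers for the functions $f_u$ in the same way. Now $\mu_J(u,v)$, for $u\in U_I$ and $v\in V_I$, reduces in constant time to an instance in $U_J\times V_J$. Our goal is to find five children of $I$, one of which attains $\mu_I(u,v)$.

**Comparing targets.** For a child $J$ of $I$, consider the sequence of steps $g_v(z)-g_v(z-1)$ within $J$. The three *keys* of $v$ for $J$ are:

- this sequence, compared lexicographically;
- its reverse, compared lexicographically;
- its sum.

Each $v\in V_I$ has at most $3B$ keys. We represent the first two kinds by their ranks, computed bottom-up. The sequence for an interval is the concatenation of those for its children, so it suffices to sort tuples of at most $B$ ranks.

**Lemma 10.** *Let $D=g_v-g_{v'}$ for two vertices $v,v'$.*

1. *The non-zero steps of $D$ change sign at most twice.*
2. *$D$ is non-decreasing on $J$ if and only if the three keys of $v$ for $J$ are all equal to, or all larger than, those of $v'$.*

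*Proof.* We first recall the usual crossing argument (cf. [13]). There are no $z_1<z_2<z_3<z_4$ with

$$\max\{D(z_1),D(z_3)\}<\min\{D(z_2),D(z_4)\}.\tag{3}$$

Take shortest paths from $a'_{z_1},a'_{z_3}$ to $v$, and from $a'_{z_2},a'_{z_4}$ to $v'$. By planarity, a path of the first pair, from some $a'_z$, meets a path of the second pair, from some $a'_{z'}$, at a vertex $c$. The triangle inequality gives

$$D(z)\ge\operatorname{dist}(c,v)-\operatorname{dist}(c,v')\ge D(z'),$$

which contradicts (3). Exchanging $v$ and $v'$ excludes (3) for $-D$ as well.

Three sign changes would give, after possibly negating $D$, five points with

$$D(z_1)<D(z_2)>D(z_3)<D(z_4)>D(z_5).$$

If $D(z_2)\le D(z_4)$, the first four points satisfy (3). Otherwise the last four satisfy (3) for $-D$. This proves part 1.

For part 2, the keys compare according to the first non-zero step, the last non-zero step, and the total change of $D$ on $J$. This proves necessity. Equal keys imply that $D$ is constant on $J$. If all three keys are larger but some step is negative, then by part 1 the function rises, falls, and rises again, ending above its start. The two ends and the two turning points then satisfy (3), a contradiction. ∎

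**Clusters and types.** Fix a non-leaf interval $I$. We define a hierarchy of *clusters*, starting with $V_I$.

For each key, sort the vertices of a cluster $C$ by that key. Make the value at every $\lceil|C|/A\rceil$-th position a *singleton bucket*. Make the open ranges before, between, and after these values *wide buckets*. There are at most $2A+1$ buckets per key, and each wide bucket contains fewer than $|C|/A$ vertices.

The vertices of each non-empty wide bucket form a subcluster of $C$. The hierarchy has depth at most $s$, and every vertex lies in at most $3B$ subclusters of each cluster containing it. So every vertex lies in $B^{O(s)}$ clusters.

The *type* of $v$ in $C$ is the tuple of its buckets. For each cluster containing $v$, we store the number of its type and pointers to its records in the subclusters.

**Lemma 11.** *A cluster has $O((AB)^9)$ types.*

*Proof.* Consider one of the three kinds of key. Write the bucket numbers of a vertex in unary, using $2A$ bits per child, and concatenate them in the order of the children.

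All differences between two such vectors within one child $J$ have the same sign. This is the sign of some step of $g_v-g_{v'}$ in $J$. By Lemma 10, there are no four positions where one vector reads $1010$ and another reads $0101$. The vectors therefore have VC-dimension at most 3, and Sauer's lemma [20] bounds their number by $O((AB)^3)$. Multiply over the three kinds. ∎

**Eliminating children.** Fix $u\in U_I$ and a cluster $C$. Let $I_1,I_2,\dots$ be the children of $I$ from left to right. The *ranking* of a vertex $v$ orders their indices by the pairs $(\mu_{I_i}(u,v),i)$. Choose a vertex $y_\theta$ of each type $\theta$.

Two types are *separated* if there is no key for which they have the same wide bucket. For separated types $\theta,\theta'$, all key comparisons between vertices of these types are determined by the types. By Lemma 10, so is the set of children on which their difference is non-decreasing, and likewise non-increasing.

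Let $\theta,\theta'$ be separated, and put $D=g_{y_\theta}-g_{y_{\theta'}}$. We say that $\theta'$ *eliminates* $j$ for $\theta$ if some $i$ precedes $j$ in the ranking of $y_{\theta'}$ and one of the following holds:

- $i<j$ and $D$ is non-decreasing on $I_i\cup\dots\cup I_j$;
- $i>j$ and $D$ is non-increasing on $I_j\cup\dots\cup I_i$.

In that case, for every $v$ of type $\theta$, all values of $g_v-g_{y_{\theta'}}$ on $I_i$ are at most all its values on $I_j$. Consequently,

$$\mu_{I_j}(u,v)-\mu_{I_i}(u,v)\ \ge\ \mu_{I_j}(u,y_{\theta'})-\mu_{I_i}(u,y_{\theta'}),$$

so $i$ also precedes $j$ in the ranking of $v$. In particular, the first index in the ranking of $v$ is never eliminated.

Call a type *resolved* if at most five indices remain after all eliminations. The next lemma confines the other types to a few subclusters.

**Lemma 12.** *There is a set of at most $3B^7$ wide buckets such that every unresolved type has one of them.*

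*Proof.* A type with no wide bucket is separated from itself, with $D=0$. It eliminates all but the first index of its own ranking. Hence every unresolved type has a wide bucket.

Label each unresolved type $\theta$ with six indices that are not eliminated for it, listed in the order of the ranking of $y_\theta$. We claim that distinct types $\theta,\theta'$ with the same label are not separated.

Suppose they are separated. By Lemma 10, two points split $I$ into three parts on each of which $D=g_{y_\theta}-g_{y_{\theta'}}$ is monotone. At most two of the six children have a split point in their interior. Of the other four, two lie in the same part. Call their indices $i,j$, with $i$ before $j$ in the label. Either $D$ or $-D$ is monotone in the direction required for elimination. So one of the two types eliminates $j$ for the other, a contradiction.

There are at most $B^6$ labels. For each label that occurs, choose one type and take all its wide buckets, of which there are at most $3B$. ∎

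**The tables and the query.** For each $u\in U_I$ we store a table indexed by the types of the cluster $V_I$. The entry of a resolved type lists its remaining children. The entry of an unresolved type names one of its buckets from Lemma 12 and points to a table for that subcluster. That table is built in the same way, once for this bucket.

Each table has at most $3B^7$ subtables, and the depth is at most $s$. Thus $u$ has $B^{O(s)}$ tables for $I$.

To compute $\mu_I(u,v)$, follow the tables of $u$ and the records of $v$ until the type of $v$ is resolved. This takes $O(s)$ time. Then recurse into the at most five listed children and return the minimum. The total query time is $O(s\,5^{s^2})$.

**Construction.** Process the intervals bottom-up, so that queries to the children of $I$ are already available. The rankings needed for one table take $(AB)^{O(1)}$ such queries. All eliminations, and the buckets of Lemma 12, are then found by brute force in $(AB)^{O(1)}$ time using the keys.

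Summing over all vertices and intervals gives time

$$M\cdot B^{O(s)}A^{O(1)}\,2^{O(s^2)}\log M=2^{O(s^2)}M^{1+O(1/s)}.$$

This also covers the keys and clusters, and proves Proposition 9. ∎

**Proof of Theorem 2.** We use three reductions.

*Acyclic graphs.* Number the vertices by a topological order $\phi$, and let $\Lambda$ exceed the sum of all lengths. Add $\Lambda(\phi(v)-\phi(u))$ to each edge $uv$ and forget the directions. A directed path from $u$ to $v$ gains exactly $\Lambda(\phi(v)-\phi(u))$. Any other path from $u$ to $v$ gains at least $2\Lambda$ more. So the undirected distance reveals both reachability and the original distance. We may now assume that the graph $H$ is undirected, simple, and connected.

*Paths that touch a shortest path.* For a shortest path $Z$ of $H$, define

$$\operatorname{via}_Z(u,v)=\min_{z\in Z}\,(\operatorname{dist}(u,z)+\operatorname{dist}(z,v)).$$

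Cut $H$ open along $Z$. That is, replace $Z$ by two copies, attach every other edge on its own side, and join the two copies of each endpoint by an edge of length zero. Both copies of $Z$ now lie on a face. Represent a query vertex on $Z$ by either copy.

A shortest path from $u$ to $z\in Z$ can follow $Z$ from the first time it touches it. Hence $\operatorname{dist}(u,z)$ is the smaller of the distances to the two copies of $z$. It follows that $\operatorname{via}_Z$ is the minimum of four instances of Proposition 9.

*Decomposition.* Fix $R=4\lceil M^{1/s}\rceil$ for the whole recursion. For a graph with at most $R$ vertices, store all distances.

For a graph with $M'>R$ vertices, compute a shortest-path tree and triangulate the embedding. The added edges serve only to define the decomposition. The edges outside the tree form a spanning tree of the dual, with maximum degree 3 and fewer than $2M'$ nodes. By Frederickson's tree partition [6], it can be split in linear time into $O(R)$ connected parts, each with at most $\lceil2M'/R\rceil$ nodes and at most three edges to other parts.

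For each dual edge between parts, take the two tree paths from the root to the endpoints of its primal edge. Build the structure for $\operatorname{via}_Z$ for each of these $O(R)$ shortest paths $Z$. Each part is associated with at most six of them. A vertex incident to faces both inside and outside a part lies on the fundamental cycle of one of its at most three outgoing edges. It therefore lies on one of the associated paths.

Call a vertex *interior* to a part if all its incident faces belong to that part. Every vertex has at least three incident triangles, so a part has at most $\lceil2M'/R\rceil\le M'/M^{1/s}$ interior vertices. Recurse on the connected components that they induce in the original graph. The recursion has depth at most $s$, and the graphs at each depth are disjoint.

For a query $(u,v)$, take a part containing a face incident to $u$. A shortest path from $u$ to $v$ either uses only interior vertices of this part or touches one of its paths. So we evaluate at most six values $\operatorname{via}_Z(u,v)$, and recurse once if $u$ and $v$ lie in the same interior component. The minimum is the distance.

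These reductions multiply the construction time by $O(sR)$ and the query time by $O(s)$, which gives the stated bounds. The two consequences follow by taking $s$ to be a large constant, or a sufficiently slowly growing function. ∎

## 5 Tradeoffs with $o(N)$ Space

We prove Theorem 3 by running the query of Section 3 without storing its tables. Take $\beta=2$. Assume that $t$ is a power of two, and pad the grid so that $t$ divides both dimensions. Call the $t\times t$ pieces *blocks*, and stop the decomposition at them.

**Sketches.** The query carries the set $X$ of its current chamber as a power-sum sketch, as in set reconciliation [16]. Fix a prime $\rho>m+n$ with $\rho=O(n)$, and store a table of inverses modulo $\rho$. Define

$$\operatorname{sk}(X)=\Big(\sum_{a\in X}a^e \bmod\rho\Big)_{0\le e<2t}.$$

The first entry gives $|X|$, and adding or removing a wire takes $O(t)$ time. Given a set $F$ of at most $2t$ wires, $\operatorname{sk}(X)$, and $\operatorname{sk}(X\setminus F)$, we recover $X\cap F$ in $O(t^2)$ time by solving a Vandermonde system.

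**Stamps.** When forming a word $E$, pass the cells block by block. Use row-major order both among the blocks and inside each block. For a child of height $h$, give each cell passed the *stamp* consisting of $h$ and its position in this global order. A letter created by Lemma 6 inherits the stamp of the letter that caused it. Stamps then increase lexicographically along every word.

When the target $v$ first leaves the current piece, choose a passed cell that has $v$ as a corner other than its top-left one. Give $v$ the stamp of that cell. By the proofs of Lemmas 6 and 7, we may take the time of its chamber, in this and every later word, to be the number of letters with stamp at most that of $v$.

**Tiles.** We divide the chambers of $W_P$ as in the construction of cuttings from levels [15]. Choose a residue modulo $t$ attained by at most $|W_P|/t$ letters. The indices with this residue, and the two ends of $K_P$, are *borders*.

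For consecutive borders $j_1<j_2$, cut the time axis greedily into ranges $[\ell_1,\ell_2]$ with at most $t$ letters equal to $j_1$ or $j_2$ among $i_{\ell_1+1},\dots,i_{\ell_2}$. The chambers in $[\ell_1,\ell_2]\times[j_1,j_2]$ form a *tile*. There are $O(|K_P|/t+|W_P|/t^2)$ tiles.

The *rim* of a tile consists of its chambers with $\ell=\ell_1$ or $j\in\{j_1,j_2\}$. It has at most $2t+1$ chambers. They can be ordered so that consecutive sets differ in at most two wires.

Let $F$ contain the wires that occupy a position in $(j_1,j_2]$ at some time in $[\ell_1,\ell_2]$. Then $|F|\le2t$, and $X\setminus F$ is the same for all chambers of the tile. Below we identify chambers with their sets.

**Lemma 13.** *Every chamber $X$ of a tile satisfies $D_X=\min_Y\,(|X\triangle Y|+D_Y)$, where $Y$ ranges over the rim.*

*Proof.* The triangle inequality gives "$\le$". For "$\ge$", use induction on time. The claim holds on the rim. By (2), any other chamber satisfies $D_X=1+\min\{D_{X^-},D_{X^+}\}$ for two earlier chambers of the tile, each differing from $X$ in one wire. Apply the induction hypothesis and $1+|X^\pm\triangle Y|\ge|X\triangle Y|$. ∎

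For a child $P'$, let $Y'$ and $c_Y$ be the chamber and integer assigned to $Y$ by Lemma 7(2). The set $Y'$ is the restriction to $K_{P'}$ of the corresponding set in the combing of $EW_P$. The observations above apply to that combing too. Thus consecutive rim sets $Y'$ differ in at most two wires, and the images of all chambers of the tile agree outside a set $F'$ of at most $2t$ wires.

For each tile we store:

- its starting stamp, $F$, and $\operatorname{sk}(X\setminus F)$;
- the rim sets restricted to $F$, encoded by consecutive differences;
- for each child, $F'$, $\operatorname{sk}(X'\setminus F')$, the sets $Y'\cap F'$ in the same encoding, and the integers $c_Y$.

This takes $O(t)$ words.

**Lemma 14.** *Given the stamp of $v$ and $\operatorname{sk}(X)$ for its chamber in $W_P$, we can compute $\operatorname{sk}(X')$ and $c_X$ in $O(t^2+\log N)$ time.*

*Proof.* The size $|X|$ determines the index $j$ of the chamber, and hence a pair of borders. Binary search by stamp finds the tile. Recover $X\cap F$ and compute $|X\triangle Y|$ for all rim sets $Y$.

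Apply the operators of $E$ to Lemma 13 and restrict to $K_{P'}$. These operations commute with minima and constants, so

$$c_X+D_{X'}=\min_Y\,(|X\triangle Y|+c_Y+D_{Y'}).$$

Wires outside $F'$ contribute equally to every term. Cancelling them gives, for every prefix $Z$ of the sorted set $F'$,

$$c_X+|(X'\cap F')\triangle Z|=\min_Y\,\big(|X\triangle Y|+c_Y+|(Y'\cap F')\triangle Z|\big).$$

All right-hand sides can be evaluated in $O(t^2)$ time. Their consecutive differences determine $X'\cap F'$, and then $c_X$. Add the wires of $X'\cap F'$ to the stored sketch. ∎

**The first and last steps.** It remains to replace the table of Lemma 7(1). Consider a child $P'$ with $K_{P'}=[p',q']$, and a block $Q$ passed while forming its word $E$. Write $K_Q=[p_Q,q_Q]$. At the time $\ell$ just before the cells of $Q$, store the $2t$ wires in positions $(p_Q,q_Q]$. For $X=X_{\ell,p_Q}$, also store $D_X(p')$ and $\operatorname{sk}(X\cap(p',q'])$.

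The letters from $Q$ only permute these $2t$ wires. For a target $v$ stamped in $Q$, we can therefore replay the combing up to its cell. Adding the wires in positions $(p_Q,\delta(v)]$ to the stored data gives the sketch and the integer of Lemma 6. This takes $O(t^2)$ time.

We then descend with Lemma 14 to a block containing $u$. That block has $2t$ wires, so the sketch reveals the entire set. This gives $d(\cdot,v)$ on the exit of the block, and (1) gives $d(u,v)$ in $O(t^2)$ time. If $v$ never leaves the current piece, we run the dynamic program directly in the block. The total query time is $O((t^2+\log N)\log N)$.

**Space and construction.** A piece $P$ and its children need $O(|K_P|+(|P|+|W_P|)/t)$ words. At each height, $\sum|K_P|=O(N/t)$ because $t\le m$. Together with Lemma 8, this gives $O(N/t)$ words per height. The strings and the table of inverses take $O(n)\subseteq O(N/t)$ more.

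To construct the data, perform the combings of Section 3. Maintain sketches only at the borders while reading $W_P$, and at the multiples of $t$ while reading $E$. There are $O((|P|+|W_P|)/t)$ updates, each taking $O(t)$ time. Initializing the sketches takes $O(t|K_P|)$ time, and forming the record of a tile takes $O(t^2)$ time. The total is $O(N)$ per height, which proves Theorem 3. ∎
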